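\documentclass[10pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}
\newtheorem{conjecture}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Diff}{\operatorname{Diff}_0(\overline{\Omega})}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}

\title{A classification of the global counterexamples to uniqueness for a Calder\'on problem with smooth conductivities}
\author{Claude}
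\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\gamma$ be a smooth anisotropic conductivity on a smooth bounded domain of $\R^n$, $n\geq 3$, and let $\lambda\neq0$ lie outside the Dirichlet spectrum of $-\dv(\gamma\nabla\cdot)$. We find all the smooth conductivities having the same DN map as $\gamma$ at frequency $\lambda$. Up to isometry, they are parametrized by an open subset of an explicit quadric of conformal factors. It follows that uniqueness fails at \emph{every} smooth conductivity, along families of arbitrarily large dimension, that it also fails in the real-analytic class, and that two frequencies always determine $\gamma$ up to isometry. The main step is a uniqueness theorem, modulo the natural gauge, for $-\dv(\gamma\nabla\cdot)+q$ with $\gamma$ and $q$ both smooth and unknown, and with no sign condition.
\end{abstract}

\tableofcontents

\section{Introduction.}

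\subsection{The inverse problem at a fixed frequency.}

The aim of this paper is to say exactly how much of a smooth anisotropic conductivity is determined by boundary measurements at one frequency. We begin with the notation.

Let $\Omega\subset\R^n$, $n\geq3$, be bounded, open and connected, with smooth boundary and outer unit normal $\nu$. All functions are real, and smooth means $C^\infty$ up to the boundary. A \emph{conductivity} is a smooth field $\gamma=(\gamma^{ik})$ of positive definite symmetric matrices. For $q\in C^\infty(\Ob)$ we put
\[
L_\gamma=-\dv(\gamma\nabla\,\cdot\,),\qquad P_{\gamma,q}=L_\gamma+q .
\]
If $0$ is not a Dirichlet eigenvalue of $P_{\gamma,q}$, the Dirichlet-to-Neumann (DN) map is defined by
\[
\Lambda[\gamma,q]:\ u_{|\partial\Omega}\longmapsto(\gamma\nabla u\cdot\nu)_{|\partial\Omega},\qquad P_{\gamma,q}u=0\ \text{ in }\Omega .
\]
The DN map of $\gamma$ at \emph{frequency} $\lambda\in\R$ is $\Lambda_{\gamma,\lambda}=\Lambda[\gamma,-\lambda]$. Whenever a DN map is written, the spectral condition needed to define it is understood.

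\subsection{Isometries and the modified Calder\'on conjecture.}

A diffeomorphism $\Psi$ acts on conductivities by
\[
\Psi_*\gamma=\Big(\frac{D\Psi\,\gamma\,(D\Psi)^T}{|\det D\Psi|}\Big)\circ\Psi^{-1}.
\]
The Riemannian metric $g_\gamma=(\det\gamma)^{1/(n-2)}\gamma^{-1}$ satisfies
\begin{equation}\label{metric}
L_\gamma=-\sqrt{\det g_\gamma}\;\Delta_{g_\gamma},\qquad g_{\Psi_*\gamma}=\Psi_*g_\gamma,\qquad g_{c^2\gamma}=c^{4/(n-2)}g_\gamma .
\end{equation}
Let $\Diff$ be the group of smooth diffeomorphisms of $\Ob$ fixing $\partial\Omega$ pointwise. All its elements preserve $\Lambda_{\gamma,0}$, and those with Jacobian one preserve $\Lambda_{\gamma,\lambda}$ for every $\lambda$. The following definition and conjecture are taken from \cite{DHKN}.

\begin{defi}
Two conductivities are \emph{isometric} if $\gamma_2=\Psi_*\gamma_1$ for some $\Psi\in\Diff$ with $\det D\Psi=1$.
\end{defi}

\begin{conjecture}\label{conj}
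If $\lambda\neq0$ and $\Lambda_{\gamma_1,\lambda}=\Lambda_{\gamma_2,\lambda}$, then $\gamma_1$ and $\gamma_2$ are isometric.
\end{conjecture}

\subsection{A short survey of earlier results.}

Daud\'e, Helffer, Kamran and Nicoleau \cite{DHKN} disproved Conjecture \ref{conj} in each class $C^k$. Near any smooth $\gamma$ they found pairs of non-isometric $C^k$ conductivities with equal DN maps, by combining a conformal factor with a diffeomorphism of prescribed Jacobian. Together with Enciso \cite{DEHKN}, they then showed that uniqueness fails densely in $C^\infty$ and in all non-analytic Gevrey classes. Our examples come from the same mechanism. The main point of this paper is that no other mechanism exists.

On the positive side, uniqueness at zero frequency is classical for scalar conductivities \cite{SU} and for analytic metrics \cite{LeU,LaU}, and the conformally transversally anisotropic case was opened in \cite{DKSU}. A recent preprint of OpenAI \cite{OA} proves uniqueness at zero frequency for all smooth metrics, even with local data. In the presence of a potential, Chen, Jiang, Liu and Tao \cite{CJLT} recover a smooth potential when the smooth metric is known. C\^arstea, Liimatainen, Lin and Trad \cite{CLLT} recover metric and potential together, up to gauge, when both are real-analytic. The Riemannian problem at high fixed frequency is studied in \cite{CKSU}. To our knowledge, the joint recovery of a smooth metric and a smooth potential was open. It reduces to \cite{OA} if both Dirichlet operators are positive, by dividing by a positive solution. No such solution exists when $\lambda$ is above the first Dirichlet eigenvalue.

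\section{Statement of the main results.}

Fix a conductivity $\gamma$ and a frequency $\lambda\neq0$ outside the Dirichlet spectrum of $L_\gamma$.

\begin{defi}
For $c\in C^\infty(\Ob)$ let $\rho_c=c^2-\lambda^{-1}c\,L_\gamma c$. We denote by $\cQ(\gamma,\lambda)$ the set of those $c$ for which
\[
c>0,\ \ \rho_c>0\ \text{ on }\Ob,\qquad c=1,\ \ \gamma\nabla c\cdot\nu=0\ \text{ on }\partial\Omega,\qquad\int_\Omega\rho_c\,dx=|\Omega| .
\]
\end{defi}

This is an open subset of a quadric hypersurface in an affine space of infinite dimension, and it contains $c=1$. Our main result identifies it with the set of isometry classes sharing the DN map of $\gamma$.

\begin{thm}\label{main}
\begin{enumerate}
\item For each $c\in\cQ(\gamma,\lambda)$ there is $\Psi_c\in\Diff$ with $\det D\Psi_c=\rho_c$. For any such $\Psi_c$, the conductivity $\gamma_c=(\Psi_c)_*(c^2\gamma)$ satisfies $\Lambda_{\gamma_c,\lambda}=\Lambda_{\gamma,\lambda}$.
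\item Every smooth conductivity $\tilde\gamma$ with $\Lambda_{\tilde\gamma,\lambda}=\Lambda_{\gamma,\lambda}$ is isometric to some $\gamma_c$.
\item If $c\neq c'$, no element of $\Diff$ maps $\gamma_c$ to $\gamma_{c'}$. In particular they are not isometric.
\end{enumerate}
\end{thm}

\begin{thm}\label{families}
For every $d\geq1$ there are pairwise non-isometric conductivities $\gamma_t$, depending smoothly on $t$ in a ball of $\R^d$ centered at $0$, such that
\[
\gamma_0=\gamma,\qquad\Lambda_{\gamma_t,\lambda}=\Lambda_{\gamma,\lambda}\quad\text{for all }t .
\]
For $t\neq0$, $\gamma_t$ is not the push-forward of $\gamma$ by any diffeomorphism of $\Ob$. Either one of the following can be required in addition:
\begin{enumerate}
\item $\gamma_t=\gamma$ outside a prescribed ball $B\Subset\Omega$;
\item every $\gamma_t$ is real-analytic on $\Ob$, provided that $\partial\Omega$ and $\gamma$ are real-analytic.
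\end{enumerate}
\end{thm}

The pairs $(\gamma,\gamma_t)$ give the main theorem of \cite{DHKN} for all $k$ at once, with $\gamma$ itself as a member of the pair. The abstract of \cite{DEHKN} describes analyticity as the exact threshold for uniqueness at non-zero frequency. Part 2 shows that, without some further hypothesis, Conjecture \ref{conj} is false for analytic conductivities too. This is consistent with \cite{CLLT}, where the conformal gauge is allowed.

A second frequency removes the ambiguity.

\begin{thm}\label{two}
If two smooth conductivities have the same DN maps at two distinct real frequencies, then they are isometric.
\end{thm}

Part 2 of Theorem \ref{main} and Theorem \ref{two} rest on the next result. For a smooth $c>0$ and a diffeomorphism $\Psi$, define the \emph{gauge transformation}
\begin{equation}\label{gauge}
(c,\Psi)\cdot(\gamma,q)=\Big(\Psi_*(c^2\gamma),\ \frac{c\,P_{\gamma,q}c}{|\det D\Psi|}\circ\Psi^{-1}\Big).
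\end{equation}

\begin{thm}\label{schr}
Let $\gamma_1,\gamma_2$ be smooth conductivities and $q_1,q_2\in C^\infty(\Ob)$. Then $\Lambda[\gamma_1,q_1]=\Lambda[\gamma_2,q_2]$ if and only if $(\gamma_2,q_2)=(c,\Psi)\cdot(\gamma_1,q_1)$ for some $\Psi\in\Diff$ and some positive $c\in C^\infty(\Ob)$ with $c=1$ and $\gamma_1\nabla c\cdot\nu=0$ on $\partial\Omega$.
\end{thm}

The overall strategy of the proof is due to \cite{OA}. One continues a mixed Green kernel towards the diagonal, uses the fact that it reproduces affine functions, and improves a bound on the difference of the metrics while the excluded tube shrinks. The local extension theorem of \cite{OA} is stated for Dirichlet Green functions of Laplace--Beltrami operators on compact manifolds, and our kernels need not be of this type. We therefore prove a purely local version, Theorem \ref{local}. Its key estimate is obtained from the Pestov identity of a negatively curved conformal metric, in place of the spherical harmonic analysis of \cite{OA}. The passage from local to global follows the Poisson embedding of \cite{LLS} in the conformal form of \cite{CLLT}; a local normalization by positive solutions also appears in \cite{CJLT}. No result of these recent preprints is assumed. We treat only full data and smooth coefficients.

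\section{Conformal factors and diffeomorphisms with prescribed Jacobian.}

\begin{lemma}\label{gaugelem}
Let $(\tilde\gamma,\tilde q)=(c,\Psi)\cdot(\gamma,q)$. Then
\begin{equation}\label{intertwine}
P_{\tilde\gamma,\tilde q}\Big(\frac uc\circ\Psi^{-1}\Big)=\frac{c\,P_{\gamma,q}u}{|\det D\Psi|}\circ\Psi^{-1}.
\end{equation}
If $\Psi\in\Diff$ and $c=1$ on $\partial\Omega$, the two Dirichlet kernels are isomorphic, and when they are trivial $\Lambda[\tilde\gamma,\tilde q]=\Lambda[\gamma,q]-\gamma\nabla c\cdot\nu$.
\end{lemma}

\begin{proof}
We have $cP_{\gamma,q}(cv)=L_{c^2\gamma}v+(cP_{\gamma,q}c)v$. Where $c=1$, we also have $c^2\gamma\nabla(u/c)=\gamma\nabla u-u\gamma\nabla c$. This settles the case $\Psi={\rm Id}$. The general case follows by changing variables in the bilinear form of the operator.
\end{proof}

By (\ref{intertwine}), compositions and inverses of gauge transformations are gauge transformations. The next lemma is Moser's construction \cite{Mos}, see also \cite{DM}. We include the proof because we need the analytic case.

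\begin{lemma}\label{moser}
Let $\rho>0$ be smooth with $\int_\Omega\rho=|\Omega|$. There is $\Psi\in\Diff$ with $\det D\Psi=\rho$. It can be taken analytic if $\partial\Omega$ and $\rho$ are analytic, and equal to the identity outside a ball $B\Subset\Omega$ if $\rho-1\in C_0^\infty(B)$.
\end{lemma}

\begin{proof}
Solve $\Delta a=\rho-1$ with $\partial_\nu a=0$, and $\Delta\theta=-1$ with $\theta_{|\partial\Omega}=0$. Then $\theta>0$ in $\Omega$ and $\nabla\theta\neq0$ on $\partial\Omega$. Put
\[
v^i=\partial_ia-\sum_k\partial_k\Big(\theta\,\frac{\partial_ia\,\partial_k\theta-\partial_ka\,\partial_i\theta}{\theta^2+|\nabla\theta|^2}\Big).
\]
Then $\dv v=\rho-1$ by antisymmetry, and $v=0$ on $\partial\Omega$. With analytic data, $a$, $\theta$ and $v$ are analytic up to the boundary \cite[Chapter 6]{Mor}. If $\rho-1\in C_0^\infty(B)$, take instead a solution $v\in C_0^\infty(B;\R^n)$ of $\dv v=\rho-1$.

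Let $\rho_s=(1-s)\rho+s$, and let $\Psi_s$ be the flow of $v/\rho_s$. Since $\partial_s\rho_s+\dv v=0$, the function $(\rho_s\circ\Psi_s)\det D\Psi_s$ does not depend on $s$. Take $\Psi=\Psi_1$.
\end{proof}

Since $cP_{\gamma,-\lambda}c=-\lambda\rho_c$, the potential of $(c,\Psi)\cdot(\gamma,-\lambda)$ equals $-\lambda$ exactly when $|\det D\Psi|=\rho_c$. The two lemmas thus prove part 1 of Theorem \ref{main}, as well as the ``if'' part of Theorem \ref{schr}.

\section{Continuation of joint solutions.}

In this section $P,P_1,P_2$ are operators of the form $L_\sigma$ on open subsets of $\R^n$. A \emph{joint solution} is a function $K(x,y)$ with $P_{1,x}K=P_{2,y}K=0$. As $P_{1,x}+P_{2,y}$ is elliptic, joint solutions are smooth and have the unique continuation property.

We call $\varphi$ a \emph{Carleman weight} for $L_\sigma$ if $d\varphi\neq0$ and, for the metric $g_\sigma$,
\begin{equation}\label{weight}
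\tr_\Pi\nabla^2\varphi>0\quad\text{for every $2$-plane $\Pi$ containing }\nabla\varphi .
\end{equation}
This is H\"ormander's bracket condition, and it depends only on the conformal class of the metric. It implies $\|e^{\tau\varphi}v\|_{L^2}\leq C\|e^{\tau\varphi}Pv\|_{L^2}$ for large $\tau$ and for $v$ supported in a fixed compact set \cite[Chapter VIII]{Ho}. The constants are stable under small smooth perturbations of $P$.

For bounded open sets $U,A\Subset O$, we say that $(U,A,O)$ \emph{has exponent} $\theta\in(0,1)$ if all solutions of $Pu=0$ in $L^2(O)$ satisfy
\[
\sup_U|u|\leq C\|u\|_{L^2(A)}^{\theta}\|u\|_{L^2(O)}^{1-\theta}.
\]

\begin{lemma}\label{three}
Let $\chi\in C_0^\infty(O)$, let $\varphi$ be a Carleman weight near $\supp\chi$, and let $\alpha<\beta$. Assume
\[
\supp d\chi\subset\{\varphi<\alpha\}\cup(A\cap\{\varphi<\beta\}),\qquad U\Subset{\rm int}\{\chi=1\}\cap\{\varphi>\alpha+\theta(\beta-\alpha)\}.
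\]
Then $(U,A,O)$ has exponent $\theta$.
\end{lemma}

\begin{proof}
The Carleman estimate for $\chi u$ and interior elliptic estimates give, for large $\tau$,
\[
\sup_U|u|\leq Ce^{\tau(1-\theta)(\beta-\alpha)}\|u\|_{L^2(A)}+Ce^{-\tau\theta(\beta-\alpha)}\|u\|_{L^2(O)}.
\]
Optimize in $\tau$.
\end{proof}

Write $\cA_p(a,b)=\{a<|x-p|<b\}$, and let $0<a<b<b'$. The following statements hold, with uniform constants, for all $P$ close enough to $-\Delta$. The required closeness depends on the sets and on the exponent.
\begin{itemize}
\item[(E1)] $(B(p,b),B(p,a),B(p,b'))$ has any exponent less than $1-\log(b/a)/\log(b'/a)$.
\item[(E2)] $(\cA_p(b,b'),\cA_p(b',2b'),\cA_p(a,3b'))$ has any exponent less than $\log(b/a)/\log(b'/a)$.
\item[(E3)] If $O$ is connected and $A\neq\emptyset$, then $(U,A,O)$ has an exponent depending only on its similarity class.
\end{itemize}
Indeed, with $t=\log|x-p|$, the functions $\pm t+\eta t^2$ are Carleman weights for $-\Delta$ on a given shell when $\eta>0$ is small. Lemma \ref{three} with radial cutoffs gives (E2) and, with the maximum principle, (E1). A chain of balls then gives (E3).

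The next lemma uses doubly orthogonal bases, a classical tool for separately harmonic functions \cite{Ze} which is also used in \cite{OA}.

\begin{lemma}\label{cross}
Suppose that $(U_j,A_j,O_j)$ has exponent $\theta_j$ for $P_j$, with $\theta_1+\theta_2>1$. Let $K$ be a bounded joint solution on $(A_1\times O_2)\cup(O_1\times A_2)$. There is a joint solution $K'$ on $U_1\times U_2$, equal to $K$ on $U_1\times(U_2\cap A_2)$, with $\sup|K'|\leq C\sup|K|$. The constant depends only on the sets, on the exponents and their constants, and on interior elliptic estimates.
\end{lemma}

\begin{proof}
Consider the restriction map from the $P_1$-solutions in $L^2(O_1)$ to $L^2(A_1)$. Let $s_k>0$ be its singular values, and $e_k$ the corresponding orthonormal basis of the orthogonal complement of its kernel. By interior regularity the map factors through Sobolev spaces of every order, so $s_k$ decays faster than any power of $k$.

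Assume $|K|\leq1$. The function $c_k(y)=s_k^{-2}\int_{A_1}K(x,y)e_k(x)\,dx$ is a $P_2$-solution on $O_2$, and $|c_k|\leq Cs_k^{-1}$. For $y\in A_2$ it equals $\langle K(\cdot,y),e_k\rangle_{L^2(O_1)}$, so there $|c_k|\leq C$. Hence
\[
|e_k(x)c_k(y)|\leq Cs_k^{\theta_1}s_k^{\theta_2-1}\quad\text{on }U_1\times U_2,
\]
and $K'=\sum e_kc_k$ converges uniformly. For $y\in A_2$, the solution $K(\cdot,y)-\sum c_k(y)e_k$ vanishes on $A_1$, and therefore on $U_1$.
\end{proof}

\begin{lemma}\label{hartogs}
Let $\Phi$ be smooth near $(x_0,y_0)$ and vanish at that point, and let $K$ be a joint solution on $\{\Phi>0\}$ near it. Suppose that
\[
\varphi_1(x)+\varphi_2(y)\leq\Phi(x,y),\qquad\varphi_1(x_0)=\varphi_2(y_0)=0,
\]
where $\varphi_j$ is a Carleman weight for $P_j$. Then $K$ extends as a joint solution to a neighborhood of $(x_0,y_0)$.
\end{lemma}

\begin{proof}
Take $x_0=y_0=0$ and drop the index $j$; the parameters below are the same for both indices. Choose $\epsilon,\varrho$ small, so that $\tilde\varphi=\varphi-\epsilon|x|^2$ is a Carleman weight near $\overline B_\varrho$, and let $|\varphi|\leq C_1|x|$ there. For $0<\eta\ll\epsilon\varrho^2$ put $\mu=\epsilon\eta^2/(100C_1^2)$ and
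\[
O=B_\varrho\cap\{\varphi>-\eta\},\qquad A=B_{3\varrho/4}\cap\{\varphi>\eta+\mu\}.
\]
Let $\chi$ be supported in $B_{2\varrho/3}\cap\{-\eta<\varphi<\eta+3\mu\}$ and equal to $1$ near $\overline B_{\varrho/2}\cap\{-\eta+\mu\leq\varphi\leq\eta+2\mu\}$. At a point of $\supp d\chi$ one of three things happens:
\begin{itemize}
\item $|x|\geq\varrho/2$, and then $\tilde\varphi<-2\eta$;
\item $\varphi\leq-\eta+\mu$, and then $|x|\geq\eta/(2C_1)$, so $\tilde\varphi\leq-\eta-24\mu$;
\item $\varphi\geq\eta+2\mu$, and then $x\in A$ and $\tilde\varphi<\eta$.
\end{itemize}
Consider the segment which leaves $0$ in the direction $\nabla\varphi(0)$ and stops when $\varphi=\eta+2\mu$. On it $\tilde\varphi\geq0$, and $\varphi>0$ except at $0$. Its endpoint lies in $A$. Let $U$ be a thin neighborhood of this segment. By Lemma \ref{three}, applied to $\tilde\varphi$ with $\alpha=-\eta-20\mu$ and $\beta=\eta$, the triple $(U,A,O)$ has an exponent greater than $1/2$.

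On $(A_1\times O_2)\cup(O_1\times A_2)$ we have $\Phi\geq\mu$, so Lemma \ref{cross} gives $K'$ on $U_1\times U_2$. The two segments define a path from $A_1\times A_2$ to $(0,0)$ which stays in $\{\Phi>0\}$ until its endpoint. By unique continuation $K'=K$ near this path. Since $d\Phi(0,0)\neq0$, the set $\{\Phi>0\}$ is connected in a small neighborhood of $(0,0)$, and $K'=K$ there.
\end{proof}

\section{A local uniqueness theorem.}

By a \emph{symmetric fundamental solution} of $P$ we mean a locally integrable kernel with $G(x,y)=G(y,x)$ and $P_xG=\delta(x-y)$. It differs by a smooth function from the kernel of a pseudodifferential parametrix.

\begin{thm}\label{local}
Let $\sigma_1,\sigma_2$ be smooth conductivities near $x_0\in\R^n$, $n\geq3$, such that the operators $P_j=L_{\sigma_j}$ annihilate affine functions. Let $G_j$ be symmetric fundamental solutions of $P_j$ near $x_0$. Suppose that $\sigma_1=\sigma_2$ on $B$ and $G_1=G_2$ on $B\times B$, where $B$ is a small open ball with $x_0\in\partial B$. Then $\sigma_1=\sigma_2$ near $x_0$.
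\end{thm}

\subsection{Blow-up and continuation away from the diagonal.}

After an affine change of variables, $x_0=0$, $\sigma_j(0)=I$, and $B$ is an ellipsoid tangent to $\{x_n=0\}$ from below. We replace $\sigma_j$ and $G_j$ by
\[
\sigma_j(\varepsilon(x-2e_n)),\qquad\varepsilon^{n-2}G_j(\varepsilon(x-2e_n),\varepsilon(y-2e_n)),
\]
and keep the same names. The point of contact is now $2e_n$. Each compact subset of $H=\{x_n<2\}$ lies in the dilated $B$ for small $\varepsilon$. As $\varepsilon\to0$, we have $\sigma_j\to I$ in $C^\infty_{\rm loc}$, and $G_j$ tends to the Newtonian kernel $G_0$ in $C^\infty_{\rm loc}(\{x\neq y\})$. Uniformly in $\varepsilon$, on bounded sets,
\begin{equation}\label{Gbound}
|\partial^\alpha_{x,y}G_j(x,y)|\leq C_\alpha|x-y|^{2-n-|\alpha|}.
\end{equation}

A \emph{bounded family} on an open set $\cN\subset\R^{2n}$ is a family of functions, indexed by $\varepsilon$, which on each $\cN'\Subset\cN$ are defined for small $\varepsilon$, are joint solutions, and are bounded uniformly in $\varepsilon$. Two families are identified if they agree on each such $\cN'$ for small $\varepsilon$. By compactness, bounded families can be glued and have the unique continuation property. The formulas
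\[
K=G_1\ \text{ if }y\in H,\qquad K=G_2\ \text{ if }x\in H
\]
define a bounded family on $\mathcal X=\{(x,y):x\neq y,\ x\in H\text{ or }y\in H\}$.

\begin{prop}\label{first}
$K$ extends to a bounded family on $\{x\neq y\}$. The remainder $R=K-G_1$ tends to $0$ in $C^\infty_{\rm loc}(\{x\neq y\})$ as $\varepsilon\to0$.
\end{prop}

\begin{proof}
Fix $p\in H$. For $L>0$ put $p'=p-Le_n/8$, and consider the triples
\[
\big(\cA_p(L/2,3L),\,B(p-Le_n,L/4),\,\cA_p(L/3,4L)\big),\quad\big(B(p',L/8+\eta L),\,B(p',L/8),\,B(p',L/6)\big).
\]
Their cross is relatively compact in $\mathcal X$. The first has an exponent depending only on $n$, by (E3). The exponent of the second tends to $1$ as $\eta\to0$, by (E1). So for some $\eta=\eta(n)>0$, Lemma \ref{cross} gives a bounded family on $\cA_p(L/2,3L)\times B(p,\eta L)$. By unique continuation in $y$, it equals $G_1$ when $y\in H$.

Next let $0<b_2<b_1$. Choose $a_2<b_2$ with $B(p,a_2)\Subset H$, and $a_1>a_2$ with $b_1/a_1>b_2/a_2$. For large $L$ consider
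\[
\big(\cA_p(b_1,L),\,\cA_p(L,2L),\,\cA_p(a_1,3L)\big),\qquad\big(B(p,b_2),\,B(p,a_2),\,B(p,\eta L/2)\big).
\]
One arm of this cross is relatively compact in $\mathcal X$, and the other in the set just obtained. For large $L$,
\[
\frac{\log(b_1/a_1)}{\log(L/a_1)}>\frac{\log(b_2/a_2)}{\log(\eta L/(2a_2))},
\]
so by (E1) and (E2) Lemma \ref{cross} applies. We get bounded families on $\cA_p(b_1,L)\times B(p,b_2)$, equal to $G_1$ when $y\in H$. By unique continuation in $y$ they glue to a family on $\cN_p^+$, where
\[
\cN_p^\pm=\{\pm(|x-p|-|y-p|)>0\}.
\]
Exchanging the variables gives a family on $\cN_p^-$. All these families equal $G_1=G_2$ on $H\times H$.

The sets $\cN_p^\pm$, $p\in H$, cover $\{x\neq y\}$. In the variables $\bar x=(x+y)/2$ and $z=x-y$ they read $\pm z\cdot(\bar x-p)>0$. A non-empty intersection of two of them has convex fibers in $z$, which are non-empty for all $\bar x$ off a line. As $n\geq3$, it is connected, and it meets $H\times H$. Hence the families glue.

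Finally, every limit of $K$ is harmonic on the connected set $\{x\neq y\}$ and equals $G_0$ on $\mathcal X$. So $K\to G_0$, and $R\to0$.
\end{proof}

\subsection{Shrinking tubes.}

Let $g=g_{\sigma_1}$, with distance $d$. The operators $P_1$ and $P_2$ are negative multiples of
\[
\Delta=\Delta_g=g^{ik}\partial_i\partial_k\quad\text{and}\quad\Delta'=(g^{ik}+h^{ik})\partial_i\partial_k,\qquad\text{where }g_{ik}h^{ik}=0 .
\]
This defines $h$, and $h\to0$ in $C^\infty_{\rm loc}$. For small $\varepsilon$, both $h$ and $R$ vanish when $|y|\leq3/2$. We shall show that $h=0$ for $|y|\leq3$.

Let $m=100n$ and $0<\delta<1$. For $N\geq1$ and $1/2\leq|y|\leq6$, define
\[
\vartheta=\frac{15}{|y|}-5,\qquad w=e^{\vartheta},\qquad S_N=\sum_{k=1}^Nw^k,\qquad r_N=\delta S_N^{-m}.
\]
We first choose $\delta$ small, and then $\varepsilon$ small in terms of $\delta$. Neither choice depends on $N$. In the rest of this section, the positive constants $C$ and $c$ do not depend on $\delta$, $\varepsilon$ or $N$.

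\begin{lemma}\label{radii}
Write $r=r_N$, $F=-\log r$ and $\Theta=r^{-1/m}$.
\begin{enumerate}
\item $r_{N+1}\leq r_N\leq Cr_{N+1}$ and $r_N\leq C\delta$. If $N=1$ or $|y|\geq4$, then $r_N\geq c\delta$. If $|y|\leq3$, then $r_N\to0$ as $N\to\infty$.
\item $|\partial^\alpha F|\leq C_\alpha\Theta^{|\alpha|}$ for $|\alpha|\geq1$. In particular $|\partial(r^{1/m})|\leq C$.
\item The metric $\hat g=r^{-2}g$ has sectional curvature at most $-cr^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part 1 follows from $S_{N+1}=w(1+S_N)$, since $w\geq1$ exactly when $|y|\leq3$.

For $1\leq k\leq N$, the coefficient of $w^{k+j}$ in $S_N^{j+1}$ is $\binom{k+j-1}{j}\geq k^j/j!$. Hence $|\partial^\alpha S_N|\leq C_\alpha S_N^{|\alpha|+1}$. As $c\leq S_N\leq\Theta$, part 2 follows.

On a $2$-plane $\Pi$, with $\perp$ denoting the component orthogonal to $\Pi$,
\[
r^{-2}\sec_{\hat g}(\Pi)=\sec_g(\Pi)-\tr_\Pi\nabla^2F-|(\nabla F)^\perp|^2 .
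\]
Now $F$ is a convex function of $\vartheta$ with derivative at least $1$. Since $g$ tends to the Euclidean metric, it is enough to check that $\tr_\Pi\nabla^2\vartheta+|(\nabla\vartheta)^\perp|^2\geq c$ in the Euclidean case. If $a\in[0,1]$ is the squared length of the projection of $y/|y|$ on $\Pi$, this quantity equals
\[
|y|^{-3}\big(15a+(1-a)(225/|y|-30)\big),
\]
which is positive for $|y|\leq6$.
\end{proof}

Let $X=B(0,8)$ and $Y=\{1<|y|<5\}$. A \emph{continuation} of $K$ to an open subset of $X\times Y$ is a joint solution equal to $K$ for $|x|>6$. We only use subsets whose fiber over $y$ is $X$ minus a small closed ball around $y$. These fibers are connected, so continuations are unique. We prove by induction the statements
\begin{itemize}
\item[$(A_N)$] $K$ has a continuation to $\{(x,y)\in X\times Y:\ d(x,y)>r_N(y)/2\}$;
\item[$(B_N)$] $|h|+|\partial h|\leq r_N^{n/2+3/4}$ on $Y$.
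\end{itemize}
By Proposition \ref{first} and Lemma \ref{radii}, for small $\varepsilon$ both hold for $N=1$. They also hold for all $N$ over $|y|\leq3/2$ and over $|y|\geq4$, even with $r_N/8$ in place of $r_N/2$. We now assume $(A_N)$ and $(B_N)$, and write $r=r_N(y)$.

\subsection{Decay of the remainder.}

Let $\|\cdot\|_y$ be the $L^2$ norm on the annulus $r<d(x,y)<4r$. We write $x=\exp_yz$, so that $|z|=|z|_g=d(x,y)$. We denote by $D$ the gradient in $z$, and by $D^\perp$ its part orthogonal to $z$.

\begin{lemma}\label{decay}
Let $y\in Y$, and let $v$ be $R(\cdot,y)$ or $\partial_{y_i}R(\cdot,y)$. For $x\in X$ with $d=d(x,y)\geq3r$,
\begin{equation}\label{dec}
|v(x)|+d\,|\partial v(x)|\leq Cr^{n/2}d^{-n}\|v\|_y .
\end{equation}
Moreover, if $\delta$ is small,
\begin{equation}\label{angular}
\|v\|_y+r\|Dv\|_y\leq Cr\|D^\perp v\|_y .
\end{equation}
\end{lemma}

\begin{proof}
For a closed hypersurface $\Sigma$ put $\{v,u\}_\Sigma=\int_\Sigma(v\,\sigma_1\nabla u-u\,\sigma_1\nabla v)\cdot\nu$. We claim that
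\begin{equation}\label{moments}
\{R(\cdot,y),u\}_{\partial X}=0\qquad\text{if $u$ is affine, or if $u=G_1(\cdot,x)$ with }x\in X .
\end{equation}
By Green's formula, $\{G_1(\cdot,y),u\}_{\partial X}$ equals $u(y)$ in the first case, and $G_1(y,x)-G_1(x,y)=0$ in the second. So in both cases the left side of (\ref{moments}) is a $P_2$-solution in $y\in B(0,6)$. It vanishes for $|y|<1$, which proves the claim. We may also differentiate (\ref{moments}) in $y$.

Let $\Sigma=\{d(\cdot,y)=2r\}$. Green's formula between $\Sigma$ and $\partial X$ now gives
\[
v(x)=\{v,\,G_1(\cdot,x)-u\}_\Sigma\qquad\text{for every affine }u .
\]
Take for $u$ the first order Taylor polynomial of $G_1(\cdot,x)$ at $y$. By (\ref{Gbound}), on $\Sigma$ the difference is $O(r^2d^{-n})$ and its gradient is $O(rd^{-n})$. Also $|v|+r|\partial v|\leq Cr^{-n/2}\|v\|_y$ on $\Sigma$, by interior estimates. This bounds $v(x)$, and differentiating the formula in $x$ bounds $\partial v(x)$.

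For (\ref{angular}), dilate $z$ so that $r=1$, and let $s=|z|$. In geodesic polar coordinates, multiply $\Delta v=0$ by $\psi(s)\partial_sv$, where $\psi\geq0$, $\psi(1)=0$ and $\psi=0$ for $s\geq3$. Integration by parts over $s>1$ gives
\[
\int\psi'\big(|\partial_sv|^2-|\nabla_{\rm tan}v|^2\big)\leq C\int\psi\,|Dv|^2,
\]
where $|\nabla_{\rm tan}v|$ is comparable to $|D^\perp v|$. Take $\psi=e^{\mu(s-1)}-1$ on $[1,2]$, with $\mu$ large and fixed. Using interior estimates and (\ref{dec}) for $s\geq2$, we obtain
\[
\|Dv\|_y\leq C\|D^\perp v\|_y+C\|v\|_y .
\]
Suppose that $\|v\|_y\leq C\|D^\perp v\|_y$ fails along a sequence with $\delta\to0$, normalized by $\|v\|_y=1$. The dilated metrics converge to the Euclidean one. By the last bound and (\ref{dec}), a subsequence converges in $L^2(1<s<4)$, and locally uniformly on $s>1$, to a non-zero harmonic function which is $O(s^{-n})$ at infinity. This limit is radial for $s<4$, so it equals $a+bs^{2-n}$ everywhere. The decay forces $a=b=0$, a contradiction.
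\end{proof}

\subsection{An estimate from the Pestov identity.}

Fix $\zeta\in C_0^\infty(Y)$ with $\zeta=1$ for $5/4\leq|y|\leq9/2$.

\begin{prop}\label{key}
Under $(A_N)$ and $(B_N)$, we have $\displaystyle\int_Y\zeta^2r^{-2}\|R(\cdot,y)\|_y^2\,dy\leq C$.
\end{prop}

\begin{proof}
We work in the tangent bundle, on $\mathcal T=\{(y,z):y\in Y,\ r\leq|z|\leq r^{1/4}\}$. Put $D_i=\partial/\partial z^i$, and let $\nabla_i=\partial/\partial y^i-\Gamma_{ij}^kz^jD_k$ be the horizontal derivatives. Indices are moved with $g$. Put $f=\nabla F$.

Let $(T_a)$ be the frame formed by the $\nabla_i$ and the $|z|D_i$, and let $[u]^2=u^2+\sum_a(T_au)^2$. The brackets of the $T_a$ are combinations of the $T_a$ with bounded coefficients. Coefficients of operators are always taken with respect to this frame. We say that a function has \emph{order} $k$ if it is $O(\Theta^k)$ and its derivatives along the frame are $O(\Theta^{k+1})$. Thus $f$ has order $1$. By $(B_N)$, $|z|^{-2}h$ has order $0$. On $\mathcal T$ we have $|z|\Theta^{12}\leq r^{1/8}\leq C\delta^{1/8}$.

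\medskip\noindent\emph{Step 1: an operator for which the tube is characteristic.}
The expansion $x=y+z-\frac12\Gamma(z,z)+O(|z|^3)$ shows that the derivative in $y^i$ at fixed $x$ is $\nabla_i-D_i+O(|z|^2)D$, where $O(|z|^2)$ is a smooth matrix. Also $g^{ij}\Gamma_{ij}^k=0$, and $z$ is a normal coordinate for $x$. Therefore
\[
\Delta_x=D\cdot D+Q_1,\qquad\Delta'_y=D\cdot D-2\nabla\cdot D+Q_2,
\]
where $Q_1,Q_2$ are second order operators whose coefficients have order $0$. The term $h^{ik}\partial_{y^i}\partial_{y^k}$ is included in $Q_2$.

Let $\phi=\log|z|+F(y)$, so that $\{\phi=0\}$ is the inner boundary of $\mathcal T$. By the Gauss lemma, $|d_x\phi|=|z|^{-1}$ and $d_y\phi=f-z/|z|^2$. Put
\[
\beta=|z|^2(g^{ik}+h^{ik})(d_y\phi)_i(d_y\phi)_k,\qquad\cL=\tfrac12(\beta\Delta_x-\Delta_y').
\]
The principal symbol of $\cL$ vanishes on $d\phi$, and $|z|^{-2}(\beta-1+2z\cdot f)$ has order $2$. Hence
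\[
\cL=\cL_0+Q_3,\qquad\cL_0=\nabla\cdot D-(z\cdot f)\,D\cdot D,
\]
where the coefficients of $Q_3$ have order $2$. Since $K$ is a joint solution and $\Delta_xG_1=\Delta_yG_1=0$,
\begin{equation}\label{source}
\cL R=\tfrac12h^{ik}\partial_{y^i}\partial_{y^k}G_1=O(|h|\,|z|^{-n}).
\end{equation}

The horizontal derivatives of $\hat g=e^{2F}g$ are
\[
\hat\nabla_i=\nabla_i-(z\cdot f)D_i-f_i\,z\cdot D+z_i\,f\cdot D .
\]
A direct computation gives
\[
\cL_1:=g^{ik}D_k\hat\nabla_i=\cL_0+(n-2)f\cdot D=r^{n-2}\cL_0\,r^{2-n}.
\]
So $\tilde\cL:=r^{n-2}\cL\,r^{2-n}=\cL_1+Q$. The principal coefficients of $Q$ have order $2$, and its other coefficients are $O(\Theta^4)$. The coefficients of $|z|\cL_1$ have order $1$.

Let $p_0$ and $p_1$ be the symmetric bilinear forms given by the second order parts of $\cL_1$ and $Q$. Define vector fields by
\[
V_ju=2|z|^2p_j(d\phi,du),\qquad V=V_0+V_1 .
\]
One finds $V_0=z^i\hat\nabla_i$, the geodesic vector field of $\hat g$. As $|z|_{\hat g}=e^\phi$, we have $V_0\phi=0$. Since $V\phi=0$ by the choice of $\beta$, we also have $V_1\phi=0$. The coefficients of $|z|^{-2}V_1$ have order $3$, and those of $|z|^{-1}V$ have order $1$.

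\medskip\noindent\emph{Step 2: the Pestov identity.}
Let $u$ be smooth on $\mathcal T$ and compactly supported in $\{y\in Y,\ r\leq|z|<r^{1/4}\}$. It need not vanish on $\{\phi=0\}$. In the next two displays all the geometric operations refer to $\hat g$, and $d\hat\mu=\det\hat g\,dy\,dz$. We recall the derivation of the identity, see \cite{Sh}. The operator $\hat g^{ik}D_k\hat\nabla_i u$ is both the vertical divergence of $\hat\nabla u$ and the horizontal divergence of $Du$. Multiply the sum of these two expressions by $-V_0u$, and integrate by parts over $|z|_{\hat g}\geq1$. Only the vertical divergence gives a boundary term. Then use the commutation formulas
\[
D(V_0u)=\hat\nabla u+V_0Du,\qquad\hat\nabla(V_0u)=V_0\hat\nabla u-\widehat{\rm Rm}(Du,z)z,
\]
and the fact that $V_0\langle\hat\nabla u,Du\rangle$ has integral zero. This gives
\[
-2\int(\hat g^{ik}D_k\hat\nabla_iu)\,V_0u\,d\hat\mu=\int\Big(|\hat\nabla u|^2-\langle\widehat{\rm Rm}(Du,z)z,Du\rangle\Big)d\hat\mu+\int_{|z|_{\hat g}=1}(V_0u)^2 .
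\]
We now return to $g$-norms. Put $d\mu=r^2d\hat\mu=r^{2-2n}\det g\,dy\,dz$, and define $dS$ on $\{\phi=0\}$ by $d\mu=d\phi\,dS$. By part 3 of Lemma \ref{radii},
\begin{equation}\label{pestov}
-2\int\cL_1u\,V_0u\,d\mu\geq c\int\big(|\hat\nabla u|^2+|z|^2|D^\perp u|^2\big)d\mu+\int_{\phi=0}|z|^{-2}(V_0u)^2dS .
\end{equation}

\medskip\noindent\emph{Step 3: the perturbation.}
Let $\mathcal P$ have second order part $a^{ab}T_aT_b$, with $a^{ab}$ symmetric, and let $W$ be a vector field with $W\phi=0$. Then
\[
-2\,\mathcal Pu\,Wu=-2T_a\big(a^{ab}T_bu\,Wu\big)+W\big(a^{ab}T_au\,T_bu\big)+\mathcal R .
\]
Here $\mathcal R$ is a quadratic form in $u$ and the $T_au$, bilinear in the coefficients of $\mathcal P$ and $W$. It contains at most one derivative, which falls on $a^{ab}$ or on a coefficient of $W$. On integration, the second term leaves no boundary term, and the first leaves $2\int_{\phi=0}a^{ab}T_a\phi\,T_bu\,Wu\,dS$. The divergence of $T_a$ for $d\mu$ is $O(\Theta)$.

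Apply this to $(\mathcal P,W)=(\cL_1,V_1)$ and to $(\mathcal P,W)=(Q,V)$. By the orders found in Step 1, all interior terms are $O(|z|\Theta^5[u]^2)$. The two boundary integrands are $|z|^{-2}V_0u\,V_1u$ and $|z|^{-2}V_1u\,Vu$. Together with the one in (\ref{pestov}), they add up to $|z|^{-2}(Vu)^2\geq0$. Therefore
\begin{equation}\label{perturbed}
c\int\big(|\hat\nabla u|^2+|z|^2|D^\perp u|^2\big)d\mu\leq-2\int\tilde\cL u\,Vu\,d\mu+C\int|z|\Theta^5[u]^2d\mu .
\end{equation}

\medskip\noindent\emph{Step 4: conclusion.}
Let $\chi_r=\chi(|z|r^{-1/4})$, where $\chi=1$ on $[0,1/2]$ and $\supp\chi\subset[0,1)$. Put
\[
\bar R=r^{n-2}R,\qquad u=\zeta\chi_r\bar R,\qquad\cG(y)=\int_{|z|>r}\big(|\hat\nabla u|^2+|z|^2|D^\perp u|^2\big)dz .
\]
On each fiber $\zeta$ and $r$ are constant, and $\chi_r=1$ for $|z|\leq4r$. So Lemma \ref{decay} gives the first of the following inequalities, and $|\nabla u-\hat\nabla u|\leq C\Theta|z||Du|$ gives the second:
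\begin{equation}\label{control}
\int_{|z|>r}\big(u^2+|z|^2|Du|^2\big)dz\leq C\cG,\qquad\int_{|z|>r}[u]^2dz\leq C\Theta^2\cG .
\end{equation}
For small $\delta$, the last term of (\ref{perturbed}) is thus absorbed by the left side. Since $|z|^{-1}|Vu|\leq|\hat\nabla u|+C|z|\Theta^3[u]$, the Cauchy--Schwarz inequality yields
\begin{equation}\label{almost}
\int_Y\cG\,r^{2-2n}dy\leq C\int|z|^2(\tilde\cL u)^2d\mu .
\end{equation}
We split
\[
\tilde\cL u=\zeta\chi_rr^{n-2}\cL R+[\tilde\cL,\zeta](\chi_r\bar R)+\zeta[\tilde\cL,\chi_r]\bar R .
\]
By (\ref{source}), $n>2$ and $(B_N)$, the first term contributes at most $C\int_Yr^{-n}|h|^2dy\leq C$ to the right side of (\ref{almost}).

On $\supp d\zeta$, either $R=0$, or $|y|\geq4$ and $r\geq c\delta$. By Proposition \ref{first}, the contribution of the second term tends to $0$ as $\varepsilon\to0$, for fixed $\delta$ and uniformly in $N$.

The third term is supported where $r^{1/4}/2\leq|z|\leq r^{1/4}$, and $|z|\,|[\tilde\cL,\chi_r]\bar R|\leq C\Theta^3[\bar R]$. We have $[R]\leq C(|R|+|\partial_xR|+|\partial_yR|)$ and $\|\partial_yR\|_y\leq Cr^{-1}\|[R]\|_y$. So (\ref{dec}) gives, on this support,
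\[
[\bar R]\leq C\Theta^2r^{n/2-1}|z|^{-n}\,\|[\bar R]\|_y .
\]
Using (\ref{control}) and $3n/4-2\geq1/4$, we get
\[
\zeta^2\int|z|^2\big([\tilde\cL,\chi_r]\bar R\big)^2dz\leq C\Theta^{10}r^{3n/4-2}\zeta^2\|[\bar R]\|_y^2\leq Cr^{1/8}\big(\cG+|d\zeta|^2\|\bar R\|_y^2\big).
\]
The part containing $\cG$ is absorbed in (\ref{almost}), and the other part is again small with $\varepsilon$. Hence $\int_Y\cG\,r^{2-2n}dy\leq C$, and the first inequality of (\ref{control}) finishes the proof.
\end{proof}

\subsection{Proof of $(B_{N+1})$.}

Let $|x|=7$. By (\ref{dec}) and Proposition \ref{key},
\[
\int_Y\zeta^2r^{-n-2}R(x,y)^2dy\leq C .
\]
Fix $y_0$ with $3/2\leq|y_0|\leq4$, and let $r_0=r(y_0)$ and $\ell=c\,r_0^{1/m}$ with $c$ small. On $B(y_0,\ell)$ we have $\zeta=1$, and $r$ is comparable to $r_0$ by Lemma \ref{radii}. By Proposition \ref{first}, we may assume that $R(x,\cdot)$ is bounded by $1$ in $C^{k}(Y)$, where $k=mn+3$. Interpolation on $B(y_0,\ell)$ gives, for $|\alpha|\leq3$,
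\[
|\partial_y^\alpha R(x,y_0)|\leq C\ell^{-n/2-3}r_0^{n/2+1}+C\ell^{k-3}\leq Cr_0^{n/2+7/8}.
\]
Now $\Delta'_yK=0$ and $\Delta_yG_1=0$ give
\[
h^{ik}\partial_{y^i}\partial_{y^k}K=-\Delta_yR,\qquad g_{ik}h^{ik}=0 .
\]
As $x$ runs over $|x|=7$, the Hessians of $G_0(x,\cdot)$ at $y_0$ are non-zero multiples of $n\,\omega\otimes\omega-I$, with $\omega$ running over the unit sphere. They span the trace-free symmetric matrices. Since $K\to G_0$ and $g\to I$, for small $\varepsilon$ this linear system controls $h$, and its derivative controls $\partial h$. Thus
\[
|h(y_0)|+|\partial h(y_0)|\leq Cr_N(y_0)^{n/2+7/8}\leq C\delta^{1/8}\,r_{N+1}(y_0)^{n/2+3/4}.
\]
For small $\delta$ this proves $(B_{N+1})$.

\subsection{Proof of $(A_{N+1})$ and end of the proof of Theorem \ref{local}.}

Now let $r=r_{N+1}$ and $\hat g=r^{-2}g$, with distance $\hat d$. Fix a constant $s_0\geq1$ with $r_N\leq s_0r_{N+1}$. For $y_0\in\overline Y$ use the coordinates $\xi=(x-y_0)/r(y_0)$. By Lemma \ref{radii}, on any fixed ball in $\xi$, the metric $\hat g$ is as close to a constant metric in $C^\infty$ as we wish when $\delta$ is small. In particular, $\hat g$-balls of radius at most $10s_0$ around $y_0$ are embedded, and on them $\hat d(\cdot,y_0)$ and $d(\cdot,y_0)/r(y_0)$ differ by a factor close to $1$.

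Let $Z(s)$ be the set of $(x,y)\in X\times Y$ with $x$ outside the closed $\hat g$-ball of center $y$ and radius $s$. By $(A_N)$, $K$ has a continuation to $Z(s_0)$. It suffices to continue it to $Z(1/4)$. Let $s$ be the infimum of the numbers in $[1/4,s_0]$ for which a continuation exists. By uniqueness, $K$ has a continuation to $Z(s)$. Suppose that $s>1/4$.

We show that $K$ extends across each point $(x_0,y_0)$ with $y_0\in\overline Y$ and $\hat d(x_0,y_0)=s$. This is already known if $|y_0|<3/2$ or $|y_0|>4$. Otherwise, consider the $\hat g$-geodesic from $y_0$ to $x_0$. Let $\Sigma$ be the hypersurface swept out by the geodesics orthogonal to it at its midpoint. Let $b$ be the signed $\hat g$-distance to $\Sigma$, positive at $x_0$. The functions
\[
\varphi_1(x)=b(x)-s/2,\qquad\varphi_2(y)=-b(y)-s/2
\]
vanish at $x_0$ and $y_0$ respectively, and $\varphi_1(x)+\varphi_2(y)\leq\hat d(x,y)-s$.

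The Hessian of $b$ annihilates the gradient of $b$. Let $\mathcal S(t)$ be its restriction to the normal space of the geodesic, at distance $t$ from the midpoint towards $x_0$. By Lemma \ref{radii} and the Riccati equation,
\[
\mathcal S'+\mathcal S^2\geq\kappa:=c\,r(y_0)^2,\qquad\mathcal S(0)=0 .
\]
Riccati comparison \cite{EH} gives $\mathcal S(t)\geq\sqrt\kappa\tanh(t\sqrt\kappa)$. The same holds for $-b$ in the other direction. So, for the metric $\hat g$, the traces in (\ref{weight}) are at least $c\,r(y_0)^2$, both for $\varphi_1$ at $x_0$ and for $\varphi_2$ at $y_0$.

The principal symbol of $P_2$ is proportional to $r^2(g^{-1}+h)$. By $(B_{N+1})$, in the coordinates $\xi$ this differs from $\hat g^{-1}$ by $O(r(y_0)^{9/4})$ in $C^1$, while $b$ is bounded in $C^2$. Hence, for small $\delta$, $\varphi_j$ is a Carleman weight for $P_j$ near the relevant point. Lemma \ref{hartogs} gives the extension.

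In $\hat g$-polar coordinates for $x$ around $y$, take these extensions on neighborhoods of the form $\mathcal U\times(s-\eta,s+\eta)$, where $\mathcal U$ is an open set of centers and directions. Over $Y$, each component of an overlap meets $Z(s)$, so the extensions agree. By compactness, $K$ has a continuation to $Z(s')$ for some $s'<s$. This contradiction proves $(A_{N+1})$.

The induction is complete, with $\delta$ and $\varepsilon$ fixed. Letting $N\to\infty$ in $(B_N)$ gives $h=0$ on $B(0,3)$, which contains $2e_n$. There $\sigma_2=a\sigma_1$ for a function $a$. Both conductivities have divergence-free columns, so $\sigma_1\nabla a=0$. As $a=1$ near the origin, $a=1$ on $B(0,3)$. Theorem \ref{local} is proved.\qed

\section{Proof of Theorem \ref{schr}.}

Write $P_j=P_{\gamma_j,q_j}$, and assume that the DN maps are equal. It is enough to find a gauge transformation relating the two pairs with $c=1$ and $\Psi={\rm Id}$ on $\partial\Omega$. The condition $\gamma_1\nabla c\cdot\nu=0$ then follows from Lemma \ref{gaugelem}.

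\subsection{Extension across the boundary.}

Let $P_jw_j=0$ with $w_j=1$ on $\partial\Omega$. The two functions have the same conormal derivative. Choose a smooth $c_j>0$ equal to $w_j$ near $\partial\Omega$, and apply $(c_j,{\rm Id})$. The DN maps remain equal, and now $q_j=0$ near $\partial\Omega$. So $\Lambda[\gamma_j,q_j]-\Lambda[\gamma_j,0]$ is smoothing.

By Lee and Uhlmann \cite{LeU}, for $n\geq3$ the full symbol of $\Lambda[\gamma,0]$ determines the Taylor series of $g_\gamma$ at the boundary, in boundary normal coordinates. We apply an element of $\Diff$ which matches the two normal collars. After this, $(\gamma_1,q_1)$ and $(\gamma_2,q_2)$ agree to infinite order on $\partial\Omega$.

Extend both pairs smoothly to $M=\{x:{\rm dist}(x,\Omega)<\eta\}$, with the same values on $E=M\setminus\Ob$. For small $\eta$ the Dirichlet problems on $M$ are still invertible, by continuity of the eigenvalues. Let $G_j$ denote their inverses and their symmetric kernels. If $f\in C_0^\infty(E)$, replace $G_1f$ inside $\Omega$ by the $P_2$-solution with the same boundary values. The Cauchy data match, so the result is $G_2f$. Hence $G_1f=G_2f$ on $E$.

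\subsection{Matching the points.}

Fix a ball $E_0\Subset E$. For $x\in M$, let $e_j(x)$ be the functional $f\mapsto G_jf(x)$ on $C_0^\infty(E_0)$.

Suppose that a distribution $\mu$ of order at most one, supported at finitely many points of $M$, annihilates all these $G_jf$. Then $G_j\mu$ vanishes on $E_0$, so by unique continuation it is supported at the same points. If it were non-zero, $\mu=P_jG_j\mu$ would have order at least two. So $\mu=0$. Consequently $e_j(x)\neq0$, the functionals at two distinct points are not proportional, and the $1$-jet of $G_jf$ at a point can be prescribed.

Let $S$ be the set of $x\in M$ such that
\[
e_1(x)=c(x)\,e_2(\Psi(x))\qquad\text{for some }\Psi(x)\in M\text{ and }c(x)\neq0 .
\]
Then $\Psi(x)$ and $c(x)$ are unique, and $\Psi$ is injective. We have $E\subset S$, with $\Psi={\rm Id}$ and $c=1$ on $E$. So $\Psi$ maps $S\cap\Ob$ into the compact set $\Ob$. Passing to the limit along subsequences, we see that $S$ is closed in $M$ and that $\Psi$ and $c$ are continuous on $S$.

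Call a point \emph{regular} if it has a neighborhood in $S$ on which $\Psi$ is a smooth local diffeomorphism, $c$ is smooth and positive, and $(\gamma_2,q_2)=(c,\Psi)\cdot(\gamma_1,q_1)$. The regular points form an open set containing $E$. Let $W$ be its component containing $E_0$. For distinct $x,x'\in W$,
\begin{equation}\label{green}
G_1(x,x')=c(x)c(x')\,G_2(\Psi(x),\Psi(x')).
\end{equation}
Indeed, this holds for $x'\in E_0$ by definition, and both sides are $P_1$-solutions in $x'$ on the connected set $W\setminus\{x\}$.

\subsection{End of the proof.}

Suppose that $W\neq M$. There is a ball $B\subset W$ with a point $x_0\in\partial B\cap(M\setminus W)$. This point lies in $S$, has $c(x_0)>0$, and is not regular. So $x_0$ and $y_0=\Psi(x_0)$ lie in $\Ob$, away from $E_0$.

Choose $f_0,\dots,f_n\in C_0^\infty(E_0)$, and put $u_j^i=G_jf_i$. We require that $u_1^0(x_0)>0$, that the $1$-jets of the $u_1^i$ at $x_0$ be independent, and that those of the $u_2^i$ at $y_0$ be independent. Up to the sign of $f_0$, each condition is the non-vanishing of a non-zero polynomial in the $f_i$, so they can be met together. Then
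\[
\Xi_j=(u_j^1/u_j^0,\dots,u_j^n/u_j^0)
\]
are coordinates near $x_0$ and $y_0$ respectively. On $S$ near $x_0$, we have $\Xi_1=\Xi_2\circ\Psi$ and $u_1^0=c\,(u_2^0\circ\Psi)$.

By (\ref{intertwine}), $(u_j^0,\Xi_j)\cdot(\gamma_j,q_j)=(\sigma_j,0)$, where $L_{\sigma_j}$ annihilates affine functions. In the coordinates $\Xi_j$, the kernel $G_j(x,x')/(u_j^0(x)u_j^0(x'))$ is a symmetric fundamental solution of $L_{\sigma_j}$. The image under $\Xi_1$ of the part of $B$ near $x_0$ contains a ball with $\Xi_1(x_0)$ on its boundary. On this ball $\sigma_1=\sigma_2$, because its points are regular, and the fundamental solutions agree by (\ref{green}).

By Theorem \ref{local}, $\sigma_1=\sigma_2$ on a ball centered at $\Xi_1(x_0)$. For every $f\in C_0^\infty(E_0)$, the two functions $(G_jf/u_j^0)\circ\Xi_j^{-1}$ solve the same equation on that ball and agree on an open subset. So they agree on the whole ball. This means that $x_0$ is regular, with $\Psi=\Xi_2^{-1}\circ\Xi_1$ and $c=u_1^0/(u_2^0\circ\Psi)$ near $x_0$. This is a contradiction.

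Thus $W=M$, and $\Psi$ is an injective local diffeomorphism equal to the identity on $E$. The set $\Psi(\Omega)$ is open and closed in $\Omega$, so $\Psi$ restricts to an element of $\Diff$. Finally $c=1$ on $\partial\Omega$ by continuity.\qed

\section{Isometry classes and proofs of the main results.}

We use Lionheart's theorem \cite{Li}: an element of $\Diff$ which is conformal for a smooth metric on $\Ob$ is the identity. By (\ref{metric}) it applies to conductivities, in the form
\begin{equation}\label{rigid}
\Psi_*(c^2\gamma)=\Psi'_*(c'^2\gamma),\quad\Psi,\Psi'\in\Diff,\quad c,c'>0\quad\Longrightarrow\quad\Psi=\Psi',\quad c=c' .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Part 1 was proved in Section 3, and part 3 follows from (\ref{rigid}). For part 2, Theorem \ref{schr} gives $(\tilde\gamma,-\lambda)=(c,\Psi)\cdot(\gamma,-\lambda)$, with the required boundary conditions on $c$. The equality of the potentials means that $\det D\Psi=\rho_c$. So $\rho_c$ is positive with integral $|\Omega|$, that is, $c\in\cQ(\gamma,\lambda)$. The map $\Psi\circ\Psi_c^{-1}$ has Jacobian one and sends $\gamma_c$ to $\tilde\gamma$.
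\end{proof}

\begin{proof}[Proof of Theorem \ref{two}]
Apply Theorem \ref{schr} at each frequency. By (\ref{rigid}), the two gauge transformations $(c,\Psi)$ coincide. Hence
\[
cL_{\gamma_1}c=\lambda\,(c^2-\det D\Psi)
\]
for two different values of $\lambda$. It follows that $\det D\Psi=c^2$ and $L_{\gamma_1}c=0$. As $c=1$ on $\partial\Omega$, we get $c=1$ and $\det D\Psi=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{families}]
In case 1, let $\mathcal V=C_0^\infty(B)$. In case 2, let $\mathcal V$ be the space of products of $\theta^2$ with polynomials, where $\theta$ is the analytic function from the proof of Lemma \ref{moser}. The elements $\psi$ of $\mathcal V$ have zero Cauchy data, and
\[
\int_\Omega\rho_{1+\psi}-|\Omega|=2\int_\Omega\psi+\mathsf b(\psi),\qquad\mathsf b(\psi)=\int_\Omega\big(\psi^2-\lambda^{-1}\gamma\nabla\psi\cdot\nabla\psi\big).
\]
Fix $\psi_0\in\mathcal V$ with $\psi_0\geq0$ and $\int\psi_0=1$. Let $\varpi=(\det\gamma)^{1/(n-2)}$. Choose a subspace $\mathcal V_d\subset\mathcal V$ of dimension $d$ which is orthogonal in $L^2$ to $1$, to $\varpi$, and to the first $k$ Dirichlet eigenfunctions of $L_\gamma$. By the implicit function theorem, for small $t\in\mathcal V_d$ there is a smooth function $s(t)=-\mathsf b(t)/2+O(|t|^3)$ such that
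\[
c_t=1+t+s(t)\psi_0\in\cQ(\gamma,\lambda).
\]
The map $t\mapsto c_t$ is injective. The functions $\rho_{c_t}-1$ lie in a finite-dimensional space, on which we choose the vector field $v$ of Lemma \ref{moser} linearly. Then $\gamma_t=\gamma_{c_t}$ depends smoothly on $t$, equals $\gamma$ at $t=0$, and has property 1 or 2. By Theorem \ref{main}, these conductivities have the same DN map and are pairwise non-isometric.

For the remaining assertion we use, as in \cite{DHKN}, the volume of $g_\gamma$, which is invariant under all diffeomorphisms. With $p=2n/(n-2)$,
\[
{\rm Vol}(g_{\gamma_t})-{\rm Vol}(g_\gamma)=\int_\Omega(c_t^p-1)\varpi=-\frac p2\,\mathsf b(t)\int_\Omega\psi_0\varpi+\frac{p(p-1)}2\int_\Omega t^2\varpi+O(|t|^3).
\]
On $\mathcal V_d$ we have $\int\gamma\nabla t\cdot\nabla t\geq\lambda_{k+1}\int t^2$, where $\lambda_{k+1}$ is the next Dirichlet eigenvalue. If $k$ is large, the quadratic part above is therefore definite. So the two volumes differ for small $t\neq0$.
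\end{proof}

\begin{rem}
The non-uniqueness comes from the fact that the density multiplying $\lambda$ is not tied to the metric. For the equation $-\Delta_gu=\lambda u$ on $\Ob$, one has $\gamma=\sqrt{\det g}\,g^{-1}$ and $q=-\lambda\sqrt{\det g}$. If two smooth metrics give the same map $\Lambda[\gamma,q]$, the factor $c$ of Theorem \ref{schr} solves
\[
\Delta_{g_1}c+\lambda\big(c-c^{(n+2)/(n-2)}\big)=0,
\]
and $c-1$ has zero Cauchy data. Unique continuation gives $c=1$. So for this equation any single frequency outside the Dirichlet spectra determines a smooth metric up to an element of $\Diff$.
\end{rem}

\end{document}
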